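# On embeddings of cube complexes in products of trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every CAT(0) cube complex of dimension $n$ embeds quasi-isometrically in a product of $3n^2-2$ trees, with constants depending only on $n$. No local finiteness, group action or colouring of hyperplanes is assumed. In particular, quadratically many trees in the clique number suffice for a right-angled Artin group, whatever the chromatic number of its graph. Every median space of rank $n$ admits a bi-Lipschitz embedding in a product of $3n^2-2$ real trees.

## §1 Introduction

A product of $n$ trees is a CAT(0) cube complex of dimension $n$. Conversely, suppose that the hyperplanes of a CAT(0) cube complex can be coloured with $m$ colours so that crossing hyperplanes get different colours. Then its 1-skeleton embeds isometrically in a product of $m$ trees. Haglund, Niblo, Sageev and Chepoi asked whether finitely many trees suffice when the degrees of vertices are bounded. The answer is negative [C-H].

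**Theorem of Chepoi and Hagen.** *There is a 5-dimensional CAT(0) cube complex of bounded degree whose 1-skeleton has no isometric embedding in a finite product of trees.*

This obstruction disappears for coarse embeddings. Wright [W] proved that the asymptotic dimension of a CAT(0) cube complex does not exceed its dimension. Dranishnikov [Dr] proved that a space of bounded geometry and asymptotic dimension $n$ embeds coarsely in a product of $n+1$ trees. For spaces of Nagata dimension $n$, Lang and Schlichenmaier [L-S] obtained a bi-Lipschitz embedding after raising the metric to a small power. None of these results gives linear control of the original distances.

**Definition.** A map $f:X\to Y$ is a *quasi-isometric embedding* if there are $K\ge1$ and $A\ge0$ such that
$$K^{-1}d(x,y)-A\le d(fx,fy)\le Kd(x,y)+A$$
for all $x,y\in X$. It is *$K$-bi-Lipschitz* if this holds with $A=0$.

**Problem 1.** *Does every $n$-dimensional CAT(0) cube complex embed quasi-isometrically in a finite product of trees? If so, can the number of trees be bounded by a polynomial in $n$?*

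For the right-angled Artin group $A_\Gamma$, the dimension is the clique number of $\Gamma$. Rull [R] embedded $A_\Gamma$ in a product of $\chi(\Gamma)$ trees of bounded valence, but the chromatic number $\chi(\Gamma)$ is unbounded already for triangle-free graphs. Recent work [B-B-P] shows that the chromatic number remains visible at large scale.

**Theorem of Bader, Bensaid and Petyt.** *If $\Gamma$ has clique number two, then $A_\Gamma$ embeds quasi-isometrically in a product of two trees if and only if $\Gamma$ is bipartite.*

The same authors raise the question of how many trees are needed when dimension-many do not suffice [B-B-P, §4]. We know of no published upper bound in terms of the dimension alone. We answer both parts of Problem 1 in the affirmative.

**Theorem 1.** *For every $n\ge1$ there is $K_n$ such that the vertex set of every CAT(0) cube complex of dimension at most $n$, with the combinatorial metric, has a $K_n$-bi-Lipschitz embedding in a product of $3n^2-2$ real trees. Consequently the complex embeds quasi-isometrically in a product of $3n^2-2$ simplicial trees.*

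**Corollary 1.** *A group acting properly and cocompactly on an $n$-dimensional CAT(0) cube complex embeds quasi-isometrically in a product of $3n^2-2$ trees. In particular, ten trees suffice for $A_\Gamma$ whenever $\Gamma$ is a finite triangle-free graph.*

Bowditch [Bo] embedded median algebras in products of real trees under a finite colourability hypothesis. For median spaces, finite rank is enough.

**Corollary 2.** *Every median metric space of rank at most $n$ has a bi-Lipschitz embedding in a product of $3n^2-2$ real trees, with a constant depending only on $n$.*

Our trees need not be locally finite, and we do not determine the least possible number of them.

In Section 2 we show that a space assembled from suitably separated pieces needs only $2d+1$ more trees than the pieces do, where $d$ bounds their Nagata dimension. It is essential that this cost is additive and independent of the number of steps in the assembly. In Section 3 we cut a cube complex into layers, and we assemble any two consecutive layers from products of simpler factors. The theorems are proved in Section 4.

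## §2 An extension theorem for maps to trees

From now on a *tree* is a complete real tree, and a product of trees has the maximum metric. The domains of our maps have integer-valued metrics. We use two standard facts.

**(T1)** An $L$-Lipschitz map from a subset of a metric space to a tree extends to an $L$-Lipschitz map of the whole space.

**(T2)** Let $[p,q;b]$ be the point of the geodesic from $p$ to $q$ at distance $\min\{b,d(p,q)\}$ from $p$. In a tree this point depends in a 1-Lipschitz way on each of $p$, $q$ and $b\ge0$.

A *$(d,r,D)$-cover* is a cover by sets of diameter at most $D$, coloured with $d+1$ colours, such that distinct sets of one colour are more than $r$ apart. A space has *dimension at most $d$ with constant $K$* if it has a $(d,r,Kr)$-cover for every $r>0$. This is the Nagata dimension, denoted by $\dim$. We quote two results.

**(N1)** [L-S] A tree has dimension at most 1, and $\dim(X\times Y)\le\dim X+\dim Y$.

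**(N2)** [B-D-L-M] Let $f:X\to Y$ be Lipschitz. Suppose there is $C$ such that, for all $r,R>0$, every subset of $X$ whose image has diameter at most $R$ has a $(d,r,C(r+R))$-cover. Then $\dim X\le d+\dim Y$.

The first lemma is the saturated union of [B-D].

**Lemma 1.** *If $A$ has a $(d,r,D)$-cover and $A'$ has a $(d,D+2r,D')$-cover, then $A\cup A'$ has a $(d,r,D'+2D+2r)$-cover.*

*Proof.* A set of the first cover is within distance $r$ of at most one set of the same colour in the second cover. If there is such a set, merge the two. ∎

**Definition.** Let $V\subset Y$. A partition of $Y\setminus V$ into *pieces* is *$\sigma$-separated over $V$* if
$$d(x,y)\ge\sigma\, d(x,V)$$
whenever $x$ and $y$ lie in different pieces. Here $\sigma>0$ and $d(x,\emptyset)=\infty$. A *$(B,\sigma)$-filtration* of $Y$ is a sequence $\emptyset=V_0\subset V_1\subset\dots\subset V_B=Y$ together with a partition of each $V_i\setminus V_{i-1}$ that is $\sigma$-separated over $V_{i-1}$.

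**Lemma 2.** *If all pieces of a $(B,\sigma)$-filtration of $Y$ have dimension at most $d$ with constant $K$, then $\dim Y\le d$ with a constant depending only on $B,\sigma,K$.*

*Proof.* Assume the conclusion for $V_{i-1}$, and let $r>0$. Put $A=\{x\in V_i: d(x,V_{i-1})>2r/\sigma\}$. Its intersections with different pieces are more than $r$ apart, so $A$ has a $(d,r,Kr)$-cover. A nearest point map $V_i\setminus A\to V_{i-1}$ moves points by at most $2r/\sigma$. Pulling back a cover of $V_{i-1}$, we obtain a $(d,(K+2)r,K'r)$-cover of $V_i\setminus A$ with $K'$ depending only on $i,\sigma,K$. Apply Lemma 1. ∎

In the next two lemmas $V\subset Y$ is nonempty and $\delta(x)=d(x,V)$. The set $Y\setminus V$ has a partition, $\sigma$-separated over $V$, into pieces of dimension at most $d$ with constant $K$. We first construct a Whitney cover, as in [L-S].

**Lemma 3.** *For every $\epsilon\in(0,\frac12]$ there are $\eta\in(0,1)$, depending only on $\epsilon,\sigma,K$, and a cover $\mathcal U$ of $Y\setminus V$ such that*

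1. *every $U\in\mathcal U$ lies in one piece, and $\operatorname{diam}U\le\epsilon\delta(x)$ for all $x\in U$;*
2. *no point lies in more than $d+1$ members;*
3. *for every $x\notin V$, the closed ball in $Y$ of radius $\eta\delta(x)$ about $x$ lies in a member.*

*Proof.* Take $a>0$ small and put $b=a/(2K+4)$. In a given piece let $Z_q=\{2^q\le\delta<2^{q+1}\}$. Choose a $(d,a2^q,Ka2^q)$-cover of $Z_q$ for even $q$, and a $(d,b2^q,Kb2^q)$-cover for odd $q$.

A set of odd level $q$ is within distance $b2^q$ of at most one set of the same colour and even level. Indeed, such sets have level $q\pm1$, and two of them would be within $(K+2)b2^q=a2^{q-1}$ of each other, which is impossible. Merge the set with this neighbour if it exists.

Now points $x,y$ in distinct sets of one colour satisfy $d(x,y)>b\delta(x)/4$. Put $\eta=\min\{b/10,\sigma/2\}$, and replace each set by the union of the closed balls of radius $\eta\delta(x)$ about its points $x$. These balls stay in the piece, and sets of one colour stay disjoint. This gives 2 and 3. The diameter of each resulting set is at most a constant depending on $K$ times $a\delta(x)$, for any of its points $x$. So 1 holds when $a$ is small enough. ∎

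Lemma 4 turns disjoint sets into branches of a tree by means of functions vanishing on their boundaries, as is done in [Dr, §3]. Whitney covers were used to patch bi-Lipschitz embeddings by Seo [S]. A separate family of trees for each colour would cost $m(d+1)$ trees. We use only $m+d$, by the shift of indices familiar from the product inequalities for dimension and Lusternik–Schnirelmann category.

**Lemma 4.** *Suppose that on each piece we are given a $K$-Lipschitz map $\psi=(\psi_1,\dots,\psi_m)$ to a product of $m$ trees. For every $\epsilon\in(0,\frac12]$ there are $\gamma\in(0,\frac12]$ and $C$, depending only on $\epsilon,\sigma,K,m,d$, with the following property.*

*Any $L_i$-Lipschitz maps $f_i:V\to T_i$ to trees, $1\le i\le m+d$, extend to $C(L_i+1)$-Lipschitz maps $F_i:Y\to T_i'$ to larger trees, such that for $x\in Y\setminus V$ and $y\in Y$:*

(a) *if $d(x,y)>\epsilon\delta(x)$, then $d(Fx,Fy)\ge\delta(x)/2$;*

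(b) *if $d(x,y)\le\gamma\delta(x)$, then $x,y$ lie in one piece and $d(Fx,Fy)\ge d(\psi x,\psi y)$.*

*Proof.* Extend each $f_i$ to $Y$ by (T1). Take $\mathcal U$ and $\eta$ from Lemma 3, and define 1-Lipschitz functions
$$\rho=\eta\delta,\qquad t_U(x)=\min\{\rho(x),\,d(x,Y\setminus U)\}.$$
At a point $x\notin V$ at most $d+1$ of the $t_U$ are nonzero, and the largest equals $\rho(x)$.

For $1\le j\le m$ and $S\subset\mathcal U$ with $1\le|S|\le d+1$, put
$$g_{j,S}=\Big(\min\big\{\tfrac{m-j+1}{m}\rho,\ \min_{U\in S}t_U\big\}-\max\big\{\tfrac{m-j}{m}\rho,\ \sup_{U\notin S}t_U\big\}\Big)_+ .$$
This function is 2-Lipschitz. Its value at $x$ is the length of the set of
$$\theta\in\big(\tfrac{m-j}{m}\rho(x),\ \tfrac{m-j+1}{m}\rho(x)\big)$$
for which $\{U:t_U(x)>\theta\}=S$. At most $d+1$ sets $S$ occur in this way. Put $\gamma=\eta/(4m(d+1))$. Then
$$\text{for every } x\notin V \text{ and every } j \text{ there is } S \text{ with } g_{j,S}(x)\ge4\gamma\delta(x).\tag{1}$$

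The *index* of $\alpha=(j,S)$ is $j+|S|-1\in\{1,\dots,m+d\}$. As $\theta$ decreases, $j$ can only increase and $S$ can only grow. Hence the sets $W_\alpha=\{g_\alpha>0\}$ of a given index are pairwise disjoint. Each lies in a member of $\mathcal U$.

For each nonempty $W_\alpha$ with $\alpha=(j,S)$ of index $i$, choose $p_\alpha\in W_\alpha$. Attach to $T_i$ at $f_i(p_\alpha)$ a new segment of length $\delta(p_\alpha)$. To its far end attach a new copy of the target tree of $\psi_j$, by the point $\psi_j(p_\alpha)$. Let $T_i'$ be the resulting tree. For $x\in W_\alpha$ let $q_\alpha(x)$ be the point $\psi_j(x)$ in this copy. Put $M_i=(L_i+K+2)/(2\gamma)$ and
$$F_i(x)=[\,f_i(x),\,q_\alpha(x);\,M_i\,g_\alpha(x)\,]\qquad(x\in W_\alpha).$$
Outside the sets $W_\alpha$ of index $i$ put $F_i=f_i$.

If $x,y$ lie in the same $W_\alpha$ of index $i$, then (T2) gives
$$d(F_ix,F_iy)\le(L_i+K+2M_i)\,d(x,y).$$
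Otherwise any function $g_\alpha$ of index $i$ that is positive at one of the points vanishes at the other. Then $d(F_ix,f_ix)$ and $d(F_iy,f_iy)$ are at most $2M_i\,d(x,y)$. This proves the Lipschitz bound.

Fix $x\notin V$ and $j$. Choose $\alpha=(j,S)$ by (1), and let $i$ be its index. If $d(x,y)\le\gamma\delta(x)$, then $g_\alpha(y)\ge2\gamma\delta(x)$. So $y\in W_\alpha$, and
$$d(f_i(y),q_\alpha(y))\le(L_i+K)\epsilon\delta(x)+\delta(p_\alpha)\le(L_i+K+2)\delta(x)\le M_i\,g_\alpha(y).$$
Thus $F_i(y)=q_\alpha(y)$, and in particular $F_i(x)=q_\alpha(x)$. Since $j$ is arbitrary, (b) follows.

If $d(x,y)>\epsilon\delta(x)$, then $y\notin W_\alpha$. The whole segment attached for $\alpha$ lies between $F_i(x)$ and $F_i(y)$. Its length is $\delta(p_\alpha)\ge\delta(x)/2$, which proves (a). ∎

**Proposition 1.** *Let $Y$ have a $(B,\sigma)$-filtration whose pieces have dimension at most $d$ with constant $K$ and admit $K$-bi-Lipschitz embeddings in products of $m$ trees. Let $V\subset Y$ be nonempty. Then any $L_i$-Lipschitz maps $f_i:V\to T_i$ to trees, $1\le i\le m+2d+1$, extend to $C(L_i+1)$-Lipschitz maps $F_i$ of $Y$ to larger trees such that*
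$$d(Fx,Fy)\ge c\,\min\{d(x,y),\ d(x,V)+d(y,V)\}.$$
*Here $C$ depends only on $B,\sigma,K,m,d$, and $c>0$ depends only on these numbers and an upper bound for the $L_i$.*

*Proof.* The minimum on the right is a pseudometric, which we denote by $\bar d$. We extend successively over the sets $Y_t=V\cup V_t$. The inequality is trivial on $Y_0=V$. Suppose that it holds on $Y_{t-1}$ with a constant $c$.

The induced partition of $Y_t\setminus Y_{t-1}$ is $\sigma$-separated over $Y_{t-1}$. Apply Lemma 4 to the first $m+d$ coordinates, with $\epsilon=\frac12$ and with $\psi$ the given embeddings. This yields a number $\gamma$. Apply it again to the other $d+1$ coordinates, with $\epsilon=\gamma$ and with $\psi$ a constant map to one tree.

Let $x,y\in Y_t$, and let $e$ be the larger of their distances to $Y_{t-1}$. By (b) for the first application and (a) for the second,
$$d(Fx,Fy)\ge\min\{\bar d(x,y)/K,\ e/2\}.$$
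Let $L$ be the Lipschitz bound for the new map. Passing to nearest points of $Y_{t-1}$ gives
$$d(Fx,Fy)\ge c\,\bar d(x,y)-2(c+L)e.$$
Use the second inequality if $e\le c\,\bar d(x,y)/(4c+4L)$, and the first otherwise. This gives the required bound on $Y_t$ with a smaller $c$. ∎

## §3 Posets of bounded width

A *$k$-antichain* in a poset is a set of $k$ pairwise incomparable elements. The *width* of a finite poset is the largest size of an antichain. For a poset $P$, let $X_k(P)$ be the set of finite down-sets of width at most $k$, with the metric $d(x,y)=|x\triangle y|$. Any two points $x,y$ are joined, through $x\cap y$, by a path of $d(x,y)$ unit steps.

Theorem 1 will follow from the next statement.

**Theorem 2.** *For every $k\ge1$ and every poset $P$, the space $X_k(P)$ has dimension at most $3k-2$ and admits a bi-Lipschitz embedding in a product of $3k^2-2$ trees.*

The constants here are automatically independent of $P$, because $X_k(P_i)$ embeds isometrically in $X_k(\bigsqcup_iP_i)$. The same remark applies to finite products of such spaces.

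The space $X_0(P)$ is a point, and $X_1(P)$ is the vertex set of a simplicial tree. For the rest of the proof we fix $k\ge2$ and assume Theorem 2 for smaller values. The word *uniform* will mean that the constants depend only on $k$.

Call a metric space *small* if it embeds isometrically in an $\ell_1$-product $\prod_iX_{\kappa_i}(P_i)$ with
$$0\le\kappa_i\le k-1,\qquad\textstyle\sum_i\kappa_i\le k.\tag{2}$$
By (N1) and the induction hypothesis, small spaces uniformly have dimension at most $d$ and uniformly embed in products of $m$ trees, where
$$d=3k-4,\qquad m=3(k-1)^2-1.\tag{3}$$
Indeed, the sums of $3\kappa_i-2$ and of $3\kappa_i^2-2$ over the nonzero $\kappa_i$ are both largest for $\kappa=(k-1,1)$.

A *good filtration* is a $(B,\sigma)$-filtration with small pieces and uniform $B,\sigma$.

**Lemma 5.** *Let $p=3k+1$, and let a poset be partitioned as $Q=Q_1\sqcup\dots\sqcup Q_p$ so that $g\le h$, $g\in Q_i$, $h\in Q_j$ imply $i\le j$. Let $Z\subset X_k(Q)$ be nonempty and closed under intersections. Suppose that $x\cap Q_i$ has width at most $k-1$ for all $x\in Z$ and all $i$. Then $Z$ has a good filtration.*

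*Proof.* The space $Z$ embeds isometrically in $\prod_iX_{k-1}(Q_i)$. Hence $\dim Z\le d_0$ with constant $K_0$, for some uniform $d_0,K_0$. Fix $\eta\in(0,\frac16]$ with $k(3K_0+2)\eta<1$.

We first observe that
$$x\in N\subset Z,\quad\operatorname{diam}N\le D\quad\Longrightarrow\quad d\big(x,\textstyle\bigcap N\big)\le kD.\tag{4}$$
Indeed, if $h\in x\setminus y$ with $y\in N$, then all elements of $x$ above $h$ also lie in $x\setminus y$. So every chain in $x\setminus\bigcap N$ has at most $D$ elements. By Dilworth's theorem, $x$ is a union of $k$ chains.

Let $\kappa^0,\kappa^1,\dots$ run periodically through all integer vectors $(\kappa_1,\dots,\kappa_p)$ satisfying (2).

*Cells.* We define cells of levels $t=0,1,\dots$. A cell is a nonempty set $U\subset Z$ with a radius $r(U)$. Write $N(U)$ for its closed $r(U)$-neighbourhood in $Z$. For a cell of level $t$ put
$$w(U)=\textstyle\bigcap N(U),$$
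$$G(U)=\{x\in N(U):\ (x\setminus w(U))\cap Q_i\text{ has width at most }\kappa^t_i\text{ for all }i\}.$$
The set $G(U)$ is small.

The only cell of level 0 is $Z$, with radius $\infty$. Note that $w(Z)\in G(Z)$. Given a cell $U$, consider on $U\setminus G(U)$ the positive finite 1-Lipschitz function
$$\delta_U(x)=\min\{r(U),\ d(x,G(U))\}.$$
For each $q\in\mathbb Z$ choose a $(d_0,\,3\eta2^q,\,3K_0\eta2^q)$-cover of $\{2^q\le\delta_U<2^{q+1}\}$. Its nonempty members, with radius $\eta2^q$, are the *children* of $U$. The *label* of a child consists of its colour and the parity of $q$.

For a child $U'$ we have $N(U')\subset N(U)$, hence $w(U)\subset w(U')$. Moreover, for $x\in U'$ the estimate (4) gives
$$d(x,w(U'))\le k(3K_0+2)\eta2^q<\delta_U(x).$$
Therefore
$$w(U')\in N(U)\setminus G(U).\tag{5}$$

*The number of levels is uniformly bounded.* Let $U_0,U_1,\dots$ be successive children, and put $w_t=w(U_t)$. For one period of the sequence $\kappa^t$, let $\mu_i$ be the largest width of $(w_{t+1}\setminus w_t)\cap Q_i$ during that period. Then $\mu_i\le k-1$. By (5), $\mu$ differs from every $\kappa^t$ in the period. Thus $\sum_i\mu_i>k$.

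If there were $pk^p$ complete periods, then $p$ of them would have the same $\mu$. From the earliest of these take a $\mu_p$-antichain in $Q_p$, from the next a $\mu_{p-1}$-antichain in $Q_{p-1}$, and so on. Let $g\in Q_i$ and $h\in Q_j$ be chosen elements with $i<j$. The hypothesis on the partition excludes $h\le g$. Also $g\le h$ is impossible, since some down-set $w_t$ contains $h$ but not $g$. So some $w_t$ contains an antichain of size $\sum_i\mu_i>k$, a contradiction.

Every point of a cell $U$ lies in $G(U)$ or in a child of $U$. It follows that the sets $G(U)$ cover $Z$.

*Separation.* The *type* of a cell is the sequence of labels leading to it. The number of types is uniformly bounded. For distinct cells $U,U'$ of one type,
$$d(N(U),N(U'))\ge r(U).\tag{6}$$
If their parents differ, this follows by induction. If they have the same parent and the same $q$, it follows from the choice of the cover. If they have the same parent and exponents $q_1\le q_2-2$, then the cells are at least $2^{q_2-1}\ge3\eta2^{q_2}$ apart, which again gives (6).

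Let $E_t$ be the union of the sets $G(U)$ over cells of level less than $t$. We claim that for a cell $U'$ of level $t\ge1$,
$$d(x,E_t)\le C_t\,r(U')\qquad(x\in N(U')),\tag{7}$$
with $C_t$ uniform. Let $U$ be the parent and $x_0\in U'$. Then $\delta_U(x_0)<2r(U')/\eta$. Either $d(x_0,G(U))<2r(U')/\eta$, or $r(U)<2r(U')/\eta$ and we apply (7) to $U$. The latter case cannot occur when $t=1$. This proves the claim by induction.

List the types in order of level. For each type in turn add all its sets $G(U)$, omitting points already added. By (6) and (7), this is a good filtration. ∎

Write $A\ll A'$ if $a<a'$ for all $a\in A$ and $a'\in A'$. Let $X_k'(Q)$ be the set of $x\in X_k(Q)$ that contain no four $k$-antichains $A_1\ll A_2\ll A_3\ll A_4$.

**Lemma 6.** *The space $X'_k(Q)$ has a good filtration.*

*Proof.* A finite poset of width $k$ has a unique *least* $k$-antichain $A$. This means that, for every $k$-antichain $A'$, each element of $A$ is less than or equal to an element of $A'$ [Di]. To see this, partition the poset into $k$ chains. Every $k$-antichain meets each chain once, and the chainwise minimum of two $k$-antichains is again an antichain.

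For $x\in X'_k(Q)$, let $A_1$ be its least $k$-antichain. Let $A_{t+1}$ be the least $k$-antichain of $\{h\in x:A_t\ll\{h\}\}$, and continue as long as one exists. We obtain a sequence of length $j(x)\in\{0,1,2,3\}$. By the defining property of least antichains, the sequence of a smaller down-set is an initial segment of the sequence of $x$.

Filter $X_k'(Q)$ by the value of $j$, and put two points in one piece when their sequences coincide. If $x,y$ have different sequences of the same length, then $j(x\cap y)<j(x)$. Since $d(x,y)\ge d(x,x\cap y)$, this is a $(4,1)$-filtration.

Consider the piece $Z$ with sequence $A_1,\dots,A_j$. It is closed under intersections. List the elements of $A_1$, then those of $A_2$, and so on, as $a_1,\dots,a_{jk}$. Put $h\in Q_i$ if $i$ is the first index with $h\not\ge a_i$, and put $h\in Q_{jk+1}$ if there is no such index. The remaining $Q_i$ are empty. This partition satisfies the order condition of Lemma 5.

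Suppose that $x\in Z$ and that $A\subset x\cap Q_i$ is a $k$-antichain, where $a_i\in A_t$. If $t>1$, then $A_{t-1}\ll A$. (The inequalities are strict because $k\ge2$.) Since $A_t$ is least, $a_i\le h$ for some $h\in A$. This contradicts the definition of $Q_i$. Likewise $x\cap Q_{jk+1}$ contains no $k$-antichain, since $j(x)=j$.

So Lemma 5 gives a good filtration of every piece $Z$. Refine each of the four stages by running the filtrations of all its pieces simultaneously. Enlarging the set already added only decreases the distance to it, so the separation conditions persist. ∎

We now cut $X_k(P)$ into layers. They play a role similar to that of distance in Hagen's contact graph [H]. Discard the elements of $P$ that belong to no member of $X_k(P)$. The *grade* $\operatorname{gr}(h)$ is the largest $s\ge0$ for which there are $k$-antichains
$$A_1\ll\dots\ll A_s\ll\{h\}.$$
It is finite and nondecreasing in $h$. Let $x^s$ and $x^{\le s}$ be the sets of elements of $x$ of grade $s$ and of grade at most $s$. Both are empty for $s<0$. Put
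$$X^{\le s}=\{x\in X_k(P):x=x^{\le s}\},$$
$$Y_{s,z}=\{x\in X^{\le s}:x^{\le s-2}=z\}\qquad(s\ge0,\ z\in X^{\le s-2}).$$

**Lemma 7.**

(a) *If $g,h\in x\in X_k(P)$ and $\operatorname{gr}(g)\ge\operatorname{gr}(h)+2$, then $h<g$.*

(b) *Any two points of $X_k(P)$ at distance one lie in a common $Y_{s,z}$.*

(c) *The map $x\mapsto x\setminus z$ embeds $Y_{s,z}$ isometrically in $X_k'(P\setminus z)$.*

*Proof.* (a) Let $s=\operatorname{gr}(g)$ and $A_1\ll\dots\ll A_s\ll\{g\}$. Since $x$ has width at most $k$, some $a\in A_s$ satisfies $h\le a$ or $a<h$. The second case gives $\operatorname{gr}(h)\ge s-1$, which is excluded. Hence $h\le a<g$.

(b) Let the points be $x$ and $x\setminus\{h\}$, and let $s$ be the largest grade in $x$. As $h$ is maximal in $x$, part (a) shows that its grade is $s-1$ or $s$.

(c) All elements of $x\setminus z$ have grade $s-1$ or $s$. Suppose that it contains $k$-antichains $A_1\ll A_2\ll A_3\ll A_4$. Take a sequence of antichains realizing the grade of an element of $A_1$, and append $A_2,A_3$ to it. This shows that the elements of $A_4$ have grade at least $s+1$, a contradiction. ∎

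## §4 Proofs of Theorems 1 and 2

*Proof of Theorem 2.* We continue the induction, with $d$ and $m$ as in (3). By Lemmas 2, 6 and 7(c), the spaces $Y_{s,z}$ uniformly have dimension at most $d$.

*Two auxiliary trees.* For $e\in\{0,1\}$ and $x\in X_k(P)$, form a word $\Psi_e(x)$ as follows. For each $s\equiv e\pmod2$, in increasing order, write the letter $(s,x^{\le s-2})$ exactly $|x^s|$ times. Words are the vertices of a simplicial tree, ordered by prefixes.

A maximal element of a down-set has one of its two largest grades, by Lemma 7(a). So adding an element appends one letter to one of the two words and changes nothing else. Hence $\Psi=(\Psi_0,\Psi_1)$ is 1-Lipschitz.

If $x^s\ne y^s$, then no letter $(t,x^{\le t-2})$ with $t\ge s+2$ occurs in the words of $y$. Therefore
$$x^s\ne y^s\quad\Longrightarrow\quad d(x,x^{\le s+1})\le2\,d(\Psi x,\Psi y).\tag{8}$$

*The dimension.* Let $A\subset X_k(P)$ have at least two points, with $\operatorname{diam}\Psi(A)\le R$. Let $s$ be the least grade for which $x^s$ is not constant on $A$. The map $x\mapsto x^{\le s+1}$ sends $A$ into a single $Y_{s+1,z}$. By (8) it moves points by at most $2R$. Pulling back a cover at scale $r+4R$ gives a $(d,r,C(r+R))$-cover of $A$, with $C$ uniform. By (N1) and (N2),
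$$\dim X_k(P)\le d+2=3k-2.$$

*Construction of the embedding.* Put $N=m+2d+1$. We construct a map $\Phi=(\Phi_0,\dots,\Phi_N)$ to a product of trees by extending it successively over the sets $X^{\le s}$. We start from the single point $X^{\le-1}$.

For fixed $s\ge0$, the sets $Y_{s,z}$ partition $X^{\le s}$. The map is already defined on
$$V_{s,z}=Y_{s,z}\cap X^{\le s-1}.$$
This set contains $z$, and $d(x,V_{s,z})=|x^s|$ for $x\in Y_{s,z}$.

Call the coordinate $i\equiv s\pmod{N+1}$ *idle* at step $s$, and put
$$\Phi_i(x)=\Phi_i(x^{\le s-1}).$$
Extend the other $N$ coordinates from $V_{s,z}$ by Proposition 1, applied in $X_k'(P\setminus z)$, and restrict them to $Y_{s,z}$. Lemmas 6 and 7(c) permit this. The enlargements of a tree for different $z$ are glued along the old tree. After all the steps we take the completed unions.

We must check that the Lipschitz constants do not grow with $s$. Let $L_{i,s}$ be the supremum over $z$ of the Lipschitz constants of $\Phi_i|_{Y_{s,z}}$, and put $L_{i,-1}=0$. For $s\ge1$ each $V_{s,z}$ lies in some $Y_{s-1,z'}$, while $V_{0,\emptyset}$ is a point. Thus
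$$L_{i,s}\le C(L_{i,s-1}+1)$$
with a uniform $C\ge1$. If $i$ was idle at step $s-1$, then $\Phi_i$ is constant on every $V_{s,z}$, and so $L_{i,s}\le C$. Each coordinate is idle once in every $N+1$ steps. Hence all $L_{i,s}$ are bounded by a uniform $L$. By Lemma 7(b), $\Phi$ is $L$-Lipschitz on $X_k(P)$.

It follows that the lower constant in Proposition 1 is uniform too:
$$d(\Phi x,\Phi y)\ge c\,\min\{d(x,y),\ |x^s|+|y^s|\}\qquad(x,y\in Y_{s,z}).\tag{9}$$

*The lower bound.* Let $x\ne y$, and put $\Delta=\max\{d(\Phi x,\Phi y),d(\Psi x,\Psi y)\}$. Below, $O(\Delta)$ denotes a quantity bounded by a uniform multiple of $\Delta$. Let $s$ be the least grade with $x^s\ne y^s$, and put $x'=x^{\le s+1}$ and $y'=y^{\le s+1}$.

By (8), $d(x,x')+d(y,y')\le4\Delta$. Hence $d(\Phi x',\Phi y')=O(\Delta)$. The points $x',y'$ lie in a common $Y_{s+1,z}$, so (9) gives
$$d(x',y')=O(\Delta)\qquad\text{or}\qquad|x^{s+1}|+|y^{s+1}|=O(\Delta).$$
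In the first case $d(x,y)=O(\Delta)$.

In the second case put $x''=x^{\le s}$ and $y''=y^{\le s}$. These points are within $O(\Delta)$ of $x$ and $y$, so $d(\Phi x'',\Phi y'')=O(\Delta)$. They agree in all grades below $s$. Thus they lie in a common $Y_{s,z'}$ and satisfy $d(x'',y'')\le|x^s|+|y^s|$. Now (9) gives $d(x'',y'')=O(\Delta)$, and again $d(x,y)=O(\Delta)$.

So $(\Phi,\Psi)$ is a bi-Lipschitz embedding. The number of trees is
$$N+3=m+2d+4=3(k-1)^2-1+2(3k-4)+4=3k^2-2.\qquad∎$$

*Proof of Theorem 1.* Fix a vertex $o$ of the complex. Let $P$ be the set of halfspaces not containing $o$, ordered by reverse inclusion. For a vertex $v$, the members of $P$ that contain $v$ form a finite down-set $x_v$. The combinatorial distance from $v$ to $v'$ is $|x_v\triangle x_{v'}|$.

Two incomparable members of $x_v$ both contain $v$ and both miss $o$, so their hyperplanes cross. At most $n$ hyperplanes can cross pairwise. Thus $v\mapsto x_v$ is an isometric embedding in $X_n(P)$, and Theorem 2 applies.

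For the last assertion, the vertex set is quasi-isometric to the complex, with constants depending only on $n$. Every real tree is quasi-isometric to a simplicial tree, with universal constants. ∎

Corollary 1 follows from the Švarc–Milnor lemma. For $A_\Gamma$ we use the universal cover of the Salvetti complex.

*Proof of Corollary 2.* A finite subset of a median space of rank at most $n$ lies in a finite median subalgebra. This subalgebra is the vertex set of a finite CAT(0) cube complex of dimension at most $n$, and its metric is given by positive weights on the hyperplanes. Approximate the weights by rational numbers, subdivide the complex and rescale. Theorem 1 then gives a $2K_n$-bi-Lipschitz embedding of the finite subset in a product of $3n^2-2$ trees.

Fix a base point. Take the pointed ultralimit of these embeddings along an ultrafilter on the finite subsets for which every point belongs to almost every subset. An ultralimit of real trees is a real tree, and the bi-Lipschitz inequalities pass to the limit. ∎

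At least $n$ trees are needed for $\mathbb Z^n$, and by [B-B-P] $n$ trees do not always suffice. Our bound is quadratic because passing from width $k-1$ to width $k$ costs a number of trees proportional to $k$.

**Problem 2.** *Can the bound in Theorem 1 be made linear in $n$?*
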